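\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{A Tanaka theorem for hard spheres and the set of stationary solutions to the inelastic Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spatially homogeneous Boltzmann equation for hard spheres in $\R^3$, with elastic or inelastic collisions. We prove that the collision operator is strictly dissipative in the Sobolev norm $\dot H^{-3}$ on the probability measures with given momentum and energy. Hence the distance between two solutions with the same momentum and energy never increases. This is a hard-sphere counterpart of Tanaka's theorem for Maxwellian molecules. We use it to determine all stationary solutions, for every coefficient of restitution and without tail or symmetry assumptions. Apart from point masses there is exactly one, up to translations and dilations. It is isotropic and attracts all solutions with the same momentum and constant energy at an exponential rate. For inelastic collisions it is the energy cascade predicted by Ben-Naim and Machta.
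\end{abstract}

\section{Introduction}

\subsection{The Boltzmann equation for hard spheres}

The velocity distribution $f_t$ of a spatially homogeneous dilute gas evolves according to
\begin{equation}\label{eq:B}
\partial_t f_t=Q(f_t,f_t),
\end{equation}
where the collision operator $Q$ depends on the interaction between the particles. For \emph{Maxwellian molecules} the collision rate does not depend on the velocities, and this makes two strong tools available. Solutions can be represented by a branching random walk, and the flow is non-expansive in suitable probability metrics. Mentemeier and Verovkin \cite{MV} used the first tool to describe the solutions of the stationary equation
\begin{equation}\label{eq:S}
Q(f,f)=0
\end{equation}
for a class of models containing elastic and inelastic Maxwellian molecules.

The basic mechanical model of a molecular or granular gas consists of \emph{hard spheres}, which collide at a rate proportional to their relative speed. Here the collision tree depends on the velocities, and the arguments behind both tools break down. The purpose of this paper is to show that hard spheres nevertheless have an explicit contracting metric, and to solve \eqref{eq:S} with it.

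\subsection{Setup and assumptions}

Fix a coefficient of restitution $\varrho\in[0,1]$, where $\varrho=1$ is the elastic case, and put
\[
\beta:=\tfrac{1+\varrho}2\in[\tfrac12,1],\qquad q:=1-\beta\in[0,\tfrac12].
\]
Let $\sigma$ be uniformly distributed on the unit sphere $S^2$. A collision turns the velocities $v,w\in\R^3$ into
\[
v'=v-\tfrac\beta2\big(v-w-|v-w|\sigma\big),\qquad w'=w+\tfrac\beta2\big(v-w-|v-w|\sigma\big).
\]
For a continuous function $\varphi$ we write
\[
[\varphi](v,w):=\E\big[\varphi(v')+\varphi(w')\big]-\varphi(v)-\varphi(w).
\]
This expression is symmetric in $(v,w)$ and vanishes for affine $\varphi$. For the energy we have
\begin{equation}\label{eq:loss}
\big[\,|\cdot|^2\big](v,w)=-\beta q\,|v-w|^2 .
\end{equation}
For finite measures $f,g$ with finite first moments, $Q(f,g)$ is the signed measure given by
\begin{equation}\label{eq:Q}
\int\varphi\,\dd Q(f,g)=\frac12\iint|v-w|\,[\varphi](v,w)\,f(\dd v)\,g(\dd w),\qquad\varphi\in C_b(\R^3).
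\end{equation}
We denote the moments and the mean collision frequency of $f$ by
\[
M_s(f):=\int|v|^s f(\dd v),\qquad \nu(f):=\iint|v-w|\,f(\dd v)f(\dd w).
\]

A \emph{stationary solution} is a probability measure $f$ with $M_1(f)<\infty$ that satisfies \eqref{eq:S}. The moment condition only says that the collision rate is finite.

A \emph{solution} of \eqref{eq:B} is a weakly continuous family $(f_t)_{t\ge0}$ of probability measures, with $M_2(f_t)$ locally bounded, such that
\begin{equation}\label{eq:weak}
\int\varphi\,\dd f_t=\int\varphi\,\dd f_0+\int_0^t\!\!\int\varphi\,\dd Q(f_s,f_s)\,\dd s,\qquad \varphi\in C_b(\R^3).
\end{equation}
By dominated convergence, \eqref{eq:weak} extends to continuous $\varphi$ of at most linear growth. In particular the mean is conserved. It need not extend to $\varphi=|\cdot|^2$, since energy may enter from infinite velocities.

Let $\cP$ be the set of centered probability measures with $M_2=3$. We call a solution \emph{isoenergetic} if $f_t\in\cP$ for almost every $t$. For $\varrho=1$ this includes the usual energy-conserving solutions, after a normalisation.

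\subsection{Ad hoc statement of the main result}

The full statements are given in Section \ref{sec:main}. The following version needs no further notation; $\widehat f$ denotes the Fourier transform of $f$.

\begin{thm}\label{thm:adhoc}
Let $\varrho\in[0,1]$. For any two isoenergetic solutions, the function
\[
t\longmapsto\int_{\R^3}\frac{|\widehat f_t(\xi)-\widehat g_t(\xi)|^2}{|\xi|^6}\,\dd\xi
\]
is nonincreasing and tends to zero exponentially fast. The set $\cP$ contains exactly one stationary solution $F_\varrho$. Every stationary solution is the image of $F_\varrho$ under a map $v\mapsto a+bv$ with $a\in\R^3$ and $b\ge0$.
\end{thm}

\subsection{Related works}

Tanaka \cite{Ta} proved that the flow for Maxwellian molecules is non-expansive in the quadratic Wasserstein distance. See \cite{TV} for a Fourier metric with the same property and \cite{BC} for inelastic Maxwellian molecules.

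For elastic hard spheres, energy-conserving solutions are unique \cite{MW,LM1} and converge to equilibrium at the rate given by the linearised spectral gap \cite{Mo,LM2}. Stability estimates are proved in \cite{FM,LM1,LM2,He}. They involve a growing prefactor or a modulus of continuity weaker than Lipschitz. For instance, under higher moment bounds, Heydecker \cite{He} obtains a Lipschitz estimate whose constant grows exponentially in time and a H\"older estimate that is uniform in time. We are not aware of an earlier explicit distance that decreases along all pairs of energy-conserving solutions in $\cP$.

Stationary solutions for inelastic Maxwellian molecules are mixtures of stable laws. This is shown in \cite{BLM} within normal domains of attraction, and in \cite{MV} under a tail bound. For general collision rates, including hard spheres, Ben-Naim and Machta \cite{BM} predicted stationary states in which energy cascades down from infinite velocities. They derived the tail exponent from the equation linearised at large velocities. In simulations in dimensions one and two, they kept the energy constant by rare injections at high speed and observed convergence to such a state. We prove that in dimension three this state is unique and globally attracting, and that there are no other nontrivial stationary solutions.

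Several ingredients come from elsewhere. Our norm is an energy distance of higher order, see \cite{Ma}. The key estimate is related to the operator inequalities of Lieb \cite{Li} and of Chen and Siedentop \cite{CS} for symmetrised products of powers of $|x|$ and $-\Delta$. As is usual for such scale-invariant inequalities, we use spherical harmonics and the Mellin transform. Lemma \ref{lem:povzner} is a reversed form of Povzner's inequality \cite{Po}. Solutions that receive energy from infinity were constructed for elastic collisions by Lu and Wennberg \cite{LW}. Proving positivity of a tail constant by holomorphic continuation is an idea from the theory of stochastic fixed-point equations, see e.g.\ \cite{BDMM}.

\subsubsection*{Structure of the paper}
Section \ref{sec:tools} introduces the collision weights and the norm. Section \ref{sec:main} states the results. The dissipation inequality is proved in Section \ref{sec:ineq}. Time-dependent solutions are treated in Section \ref{sec:time} and stationary solutions in Section \ref{sec:stat}. The letters $c,C$ denote positive constants that may change from line to line.

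\section{Collision weights and potentials}\label{sec:tools}

\subsection{Collision with a particle at rest}

Let $w=0$ and $v\ne0$. Put $R_1=|w'|/|v|$ and $R_2=|v'|/|v|$. Let $Z_1$ and $Z_2$ be the cosines of the angles that $w'$ and $v'$ make with $v$. Then $Z_1^2=(1-\sigma\cdot v/|v|)/2$ is uniform on $[0,1]$, and
\begin{equation}\label{eq:weights}
R_1=\beta Z_1,\qquad R_2^2=1-(1-q^2)Z_1^2,\qquad R_2Z_2=1-\beta Z_1^2=\frac{q+R_2^2}{1+q}.
\end{equation}
All four variables lie in $[0,1]$. With $\gamma:=2/(1-q^2)$, the density of $R_2$ is $\gamma r$ on $[q,1]$, and
\begin{equation}\label{eq:means}
\E R_2=\frac23\Big(q+\frac1{1+q}\Big),\qquad \E[R_2Z_2]=\frac{1+q}2 .
\end{equation}
As in \cite{MV} we consider the function
\[
m(s):=\E[R_1^s+R_2^s]=\frac{2}{s+2}\Big(\beta^s+\frac{1-q^{s+2}}{1-q^2}\Big).
\]
It satisfies $m'<0$, $m(1)\ge10/9$ and $m(2)=1-\beta q$. Hence there is a unique $\alpha\in(1,2]$ with
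\begin{equation}\label{eq:alpha}
m(\alpha)=1,
\end{equation}
and $\alpha<2$ if and only if $\varrho<1$.

\subsection{The norm}

Let $\cM$ be the space of signed measures $h$ on $\R^3$ with
\[
\int(1+|v|^2)\,\dd|h|<\infty,\qquad\int\dd h=0,\qquad\int v\,\dd h=0 .
\]
Let $\cM_0$ be the subspace on which also $\int|v|^2\dd h=0$. For $h\in\cM$ we have $|\widehat h(\xi)|\le C\min(1,|\xi|^2)$, so
\begin{equation}\label{eq:norm}
\norm h^2:=\frac{12}{\pi^2}\int|\widehat h(\xi)|^2\,|\xi|^{-6}\,\dd\xi
\end{equation}
defines a norm on $\cM$. To express it in velocity space, let
\[
G(x,y):=|x-y|^3-|x|^3-|y|^3+3(|x|+|y|)\,x\cdot y,\qquad \varphi_h(x):=\int G(x,y)\,h(\dd y).
\]
A Taylor expansion in the smaller of the two variables gives
\begin{equation}\label{eq:G}
|G(x,y)|\le10\,|x|\,|y|\min(|x|,|y|).
\end{equation}
Thus the \emph{potential} $\varphi_h$ is continuous and grows at most linearly.

We shall use the following approximation. Given $h$ in $\cM$ or $\cM_0$, we truncate it, mollify it, and correct its moments by small multiples of fixed test functions. This gives $h_n\in C_c^\infty$ in the same space such that $(1+|v|^2)h_n\to(1+|v|^2)h$ weakly, with bounded and tight total variation measures. By dominated convergence and the Stone--Weierstrass theorem,
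\begin{equation}\label{eq:approx}
\norm{h_n}\to\norm h\qquad\text{and}\qquad\iint k\,\dd h_n\,\dd h_n\to\iint k\,\dd h\,\dd h
\end{equation}
for every continuous $k$ with $|k(x,y)|\le C(1+|x|^2)(1+|y|^2)$.

\begin{lem}\label{lem:norm}
For $h\in\cM$ we have $\norm h^2=\int\varphi_h\,\dd h$. If moreover $h\in C_c^\infty$, then $\varphi_h$ equals $|\cdot|^3*h$ minus its first-order Taylor polynomial at $0$, and with $\psi:=\Delta\varphi_h$,
\[
(-\Delta)^3\varphi_h=96\pi h,\qquad 96\pi\norm h^2=\int|\nabla\psi|^2\,\dd x .
\]
\end{lem}

\begin{proof}
By \eqref{eq:G} and \eqref{eq:approx} we may take $h\in C_c^\infty$. The description of $\varphi_h$ holds because $h$ has zero mass and mean. For the same reason, the derivatives of $\varphi_h$ of order $j$ are $O(|x|^{1-j})$ at infinity. From $\Delta|x|^3=12|x|$ and $\Delta|x|=2/|x|$ we get $(-\Delta)^3\varphi_h=96\pi h$. Three integrations by parts give $96\pi\int\varphi_hh\,\dd x=\int|\nabla\psi|^2\dd x$. Finally $|\widehat{\nabla\psi}|=96\pi|\widehat h|\,|\xi|^{-3}$, and Plancherel's theorem completes the proof.
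\end{proof}

If $h\in\cM$ has a third moment, the lemma says that $\norm h^2=\iint|x-y|^3h(\dd x)h(\dd y)$.

Let $\cK\supset\cP$ be the weakly compact set of centered probability measures with $M_2\le3$. On $\cK$, weak convergence implies convergence for $\norm\cdot$, by dominated convergence. By compactness the two topologies agree, and $\cK$ has finite diameter. The maps $\nu$ and $f\mapsto\int\varphi\,\dd Q(f,f)$, for $\varphi\in C_b$, are continuous on $\cK$. An isoenergetic solution lies in $\cK$ at all times.

\subsection{The dissipation form}

For $h\in\cM$ and $w\in\R^3$ we define
\[
D_w(h):=-\int|v-w|\,[\varphi_h](v,w)\,h(\dd v).
\]
By \eqref{eq:G}, this is a quadratic form in $h$ whose kernel is continuous and bounded by $C(|v|+|w|)^2|y|^2$. So \eqref{eq:approx} applies to it.

Let $f,g$ be probability measures with finite second moments and equal means, and let $h=f-g$. Since $Q$ is symmetric and bilinear,
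\begin{equation}\label{eq:polar}
\int\varphi_h\,\dd\big(Q(f,f)-Q(g,g)\big)=-\frac12\int D_w(h)\,(f+g)(\dd w).
\end{equation}

\section{Main results}\label{sec:main}

\subsection{The dissipation inequality}

All our results rest on the following theorem.

\begin{thm}\label{thm:ineq}
There is an absolute constant $\kappa>0$ such that for all $\varrho\in[0,1]$, $h\in\cM_0$ and $w,\tilde w\in\R^3$,
\begin{equation}\label{eq:two}
D_w(h)+D_{\tilde w}(h)\ge4\kappa\,|w-\tilde w|\,\norm h^2 .
\end{equation}
Consequently, if $f$ and $g$ are probability measures with the same mean and the same finite second moment, then
\begin{equation}\label{eq:diss}
\int\varphi_{f-g}\,\dd\big(Q(f,f)-Q(g,g)\big)\le-\kappa\big(\nu(f)+\nu(g)\big)\norm{f-g}^2 .
\end{equation}
\end{thm}

\begin{rem}
The condition on the energies cannot be dropped. For $\varrho=1$ and two centered Maxwellians of different temperatures, the left side of \eqref{eq:diss} is zero.
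\end{rem}

\subsection{Time-dependent solutions}

\begin{thm}\label{thm:tanaka}
Let $\varrho\in[0,1]$. Let $(f_t)$ and $(g_t)$ be solutions with the same mean and with $M_2(f_t)=M_2(g_t)$ for almost every $t$. Then for all $0\le s\le t$,
\begin{equation}\label{eq:tanaka}
\norm{f_t-g_t}\le\exp\Big(-\kappa\int_s^t\big(\nu(f_r)+\nu(g_r)\big)\dd r\Big)\norm{f_s-g_s}.
\end{equation}
\end{thm}

No density, entropy, symmetry or moment beyond the second is required.

\begin{thm}\label{thm:flow}
Let $\varrho\in[0,1]$. Each $f_0\in\cP$ is the initial value of exactly one isoenergetic solution. There are $C,\lambda>0$, depending only on $\varrho$, such that any two isoenergetic solutions satisfy
\begin{equation}\label{eq:exp}
\norm{f_t-g_t}\le\min\big(1,Ce^{-\lambda t}\big)\,\norm{f_0-g_0},\qquad t\ge0 .
\end{equation}
There is exactly one stationary solution $F_\varrho\in\cP$. In particular, every isoenergetic solution converges to $F_\varrho$ exponentially fast.
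\end{thm}

\begin{rem}
For $\varrho=1$, $F_1$ is the standard Maxwellian. Convergence to it is known with the sharp rate \cite{Mo,LM2}, which we do not recover. The new statement in this case is the contraction between arbitrary solutions.

For $\varrho<1$, we obtain isoenergetic solutions by returning the dissipated energy to the gas at a speed that tends to infinity, as in the simulations of \cite{BM}. Two freely cooling solutions generally have different energies, and we make no claim about self-similar cooling.
\end{rem}

\subsection{Stationary solutions}

\begin{thm}\label{thm:stat}
Let $\varrho\in[0,1]$, and let $V$ have law $F_\varrho$.
\begin{enumerate}
\item[(i)] The stationary solutions are exactly the laws of $a+bV$ with $a\in\R^3$ and $b\ge0$.
\item[(ii)] $F_\varrho$ is invariant under orthogonal maps and has a Lebesgue density.
\item[(iii)] If $\varrho<1$, then with $\alpha\in(1,2)$ from \eqref{eq:alpha}, the limit $\lim_{r\to\infty}r^{1+\alpha}\,\mathbb P(|V|>r)$ exists and lies in $(0,\infty)$.
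\end{enumerate}
\end{thm}

The tail index is thus $1+\alpha$, compared with $\alpha$ for Maxwellian molecules. It corresponds to the exponent $4+\alpha$ for the density. For $\varrho=0$ this is $5.2336\ldots$, the value found in \cite{BM}.

The inequality also applies to the diffusively heated granular gas. Its steady states exist for inelastic collisions \cite{GPV} and are unique for $\varrho$ close to $1$ \cite{MM}. We can exclude symmetry breaking for every $\varrho$.

\begin{cor}\label{cor:heat}
Let $\varrho\in[0,1)$ and $\theta>0$. A probability measure with finite second moment that solves $Q(f,f)+\theta\Delta f=0$ in the sense of distributions is determined by its mean and its second moment. In particular, it is isotropic about its mean.
\end{cor}

\section{Proof of the dissipation inequality}\label{sec:ineq}

By \eqref{eq:approx} it suffices to prove \eqref{eq:two} for $h\in\cM_0\cap C_c^\infty$, and we fix such an $h$. All constants in this section are absolute. We first diagonalise $D_0$ (Lemma \ref{lem:plancherel}) and show that its symbol is positive (Lemma \ref{lem:symbol}). This controls $\psi$ outside a ball, up to a six-dimensional space (Lemma \ref{lem:one}). A second centre then removes that space.

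\subsection{Separation of variables}

Let $Y$ run through an orthonormal basis of $L^2(S^2)$ consisting of real spherical harmonics, and let $l$ be the degree of $Y$. Write $x=r\omega$ with $r=e^t$ and $\omega\in S^2$, let $\partial=\dd/\dd t$, and put
\[
u_Y(t):=e^{-t}\!\int_{S^2}\varphi_h(e^t\omega)Y(\omega)\,\dd\omega,\qquad
\psi_Y(t):=e^{t}\!\int_{S^2}\psi(e^t\omega)Y(\omega)\,\dd\omega .
\]
Since $\Delta(r^sY)=(s-l)(s+l+1)r^{s-2}Y$, we have
\begin{equation}\label{eq:psiY}
\psi_Y=(\partial+1-l)(\partial+l+2)u_Y .
\end{equation}
Likewise, the $Y$-coefficient of $96\pi r^5h=r^5(-\Delta)^3\varphi_h$ is $A_l(\partial)u_Y$, where
\[
A_l(z):=\prod_{j\in\{l-2,\,l,\,l+2\}}(j+z)(j+1-z).
\]

Averaging over the circle $\{\omega':\omega'\cdot\omega=Z\}$ multiplies the $Y$-coefficient of a function by $P_l(Z)$, where $P_l$ is the Legendre polynomial (Funk--Hecke formula). As $\varphi_h(0)=0$, the $Y$-coefficient of $[\varphi_h](e^t\omega,0)$ is therefore $e^t(K_lu_Y-u_Y)(t)$, with
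\[
K_lu(t):=\E\sum_{j=1}^2R_jP_l(Z_j)\,u(t+\log R_j).
\]
Parseval's identity on a ball containing the support of $h$ gives
\begin{equation}\label{eq:sum}
96\pi D_0(h)=\sum_YI_l(u_Y),\qquad I_l(u):=\int_\R A_l(\partial)u\cdot(u-K_lu)\,\dd t .
\end{equation}

We need the behaviour of $u_Y$ at both ends. The function $\varphi_h$ is smooth and $O(|x|^2)$ at $0$. Hence $u_Y$ and all its derivatives are $O(e^t)$ as $t\to-\infty$. For large $r$, expanding $|\omega-y/r|^3$ shows that $r^{-1}\varphi_h(r\omega)$ is a smooth function of $(1/r,\omega)$ up to $1/r=0$. Its value there is
\[
\frac32\int\big(|y|^2+(\omega\cdot y)^2\big)h(y)\,\dd y+3\,\omega\cdot\!\int|y|\,y\,h(y)\,\dd y .
\]
Because $\int|y|^2h\,\dd y=0$, this function of $\omega$ contains only harmonics of degrees $1$ and $2$. This is the only place where the energy condition is used. Thus, as $t\to+\infty$, the function $u_Y-u_Y(\infty)$ and all its derivatives are $O(e^{-t})$, and
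\[
u_Y(\infty)=0\quad\text{unless }l\in\{1,2\}.
\]

For $\Re z>-1$ and $\tau\in\R$ define
\[
k_l(z):=\E\sum_{j=1}^2R_j^{1+z}P_l(Z_j),\qquad S_l(\tau):=\Re\big[A_l(-i\tau)\,(1-k_l(i\tau))\big].
\]
With $\widehat u(\tau)=\int e^{-i\tau t}u(t)\,\dd t$, the operator $K_l$ is the Fourier multiplier $k_l(i\tau)$.

\begin{lem}\label{lem:plancherel}
For $u=u_Y$ we have
\[
I_l(u)\ge J_l(u):=\frac1{2\pi}\int_\R\frac{S_l(\tau)}{\tau^2}\,\big|\widehat{u'}(\tau)\big|^2\,\dd\tau .
\]
\end{lem}

\begin{proof}
If $u(\infty)=0$, then $u$ is a Schwartz function, and Plancherel's theorem gives equality. It remains to consider $l\in\{1,2\}$. Here $A_l(0)=0$. Since $S_l$ is smooth and even, $S_l(\tau)/\tau^2$ is locally bounded, and it has polynomial growth.

The function $u_T:=u-u(\cdot-T)$ is a Schwartz function with
\[
|\widehat{u_T}(\tau)|^2=2(1-\cos T\tau)\,|\widehat{u'}(\tau)|^2/\tau^2 .
\]
By Plancherel's theorem and the Riemann--Lebesgue lemma, $I_l(u_T)\to2J_l(u)$ as $T\to\infty$.

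On the other hand, with $\tilde u:=u-K_lu$, translation invariance gives
\[
I_l(u_T)=2I_l(u)-\int_\R A_l(\partial)u(t)\,\big(\tilde u(t-T)+\tilde u(t+T)\big)\,\dd t .
\]
The function $A_l(\partial)u$ is integrable, with integral $A_l'(0)u(\infty)$. The function $\tilde u$ is bounded, with limit $0$ at $-\infty$ and limit $(1-k_l(0))u(\infty)$ at $+\infty$. Letting $T\to\infty$, we find
\[
I_l(u)=J_l(u)+\tfrac12A_l'(0)\,\big(1-k_l(0)\big)\,u(\infty)^2 .
\]
By \eqref{eq:weights}, $k_1(0)=1$, so the last term vanishes for $l=1$. For $l=2$ we have $A_2'(0)=120$, and $k_2(0)\le k_1(0)=1$ because $P_2\le P_1$ on $[0,1]$. So the last term is nonnegative.
\end{proof}

\subsection{Positivity of the symbol}

\begin{lem}\label{lem:symbol}
There is $c>0$ such that, for all $\varrho\in[0,1]$ and $\tau\in\R$,
\[
S_l(\tau)\ge c\,\tau^2(1+\tau^2)^2\quad(l\le2),\qquad\qquad S_l(\tau)\ge c\,(l^2+\tau^2)^3\quad(l\ge3).
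\]
\end{lem}

\begin{proof}
Step 1 computes $k_0,k_1,k_2$ and collects elementary bounds. Step 2 treats $l\le2$, where the denominators of $k_l$ cancel against factors of $A_l$. Step 3 treats $l\ge3$ by comparing $|k_l|$ with the argument of $A_l$. Throughout, $z=i\tau$ and $X=\tau^2$. By continuity we may assume $\tau\neq0$.

\medskip
\textbf{Step 1}: By \eqref{eq:weights},
\[
k_l(z)=2\beta^{1+z}H_l(z)+\gamma\int_q^1r^{2+z}P_l\Big(\frac{q+r^2}{(1+q)r}\Big)\dd r,\qquad H_l(z):=\int_0^1y^{2+z}P_l(y)\,\dd y .
\]
The classical formula for these moments of $P_l$ \cite[7.126]{GR} amounts to
\begin{equation}\label{eq:H}
H_0=\frac1{z+3},\qquad H_1=\frac1{z+4},\qquad H_{l+2}=\frac{z+2-l}{z+l+5}\,H_l .
\end{equation}
Let $\delta:=(1-q)/(1+q)\in[\frac13,1]$ and $p_\pm(z):=(z+3)^2\pm3\delta(z+3)+3\delta^2-1$. Integrating powers of $r$ gives
\begin{align*}
(z+3)\,k_0&=2\beta^{1+z}+\gamma-\gamma q^{3+z},\\
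(z+2)(z+4)\,k_1&=2\beta^{1+z}(z+2)+\gamma(z+3-\delta)-\gamma q^{3+z}(z+3+\delta),\\
(z+1)(z+3)(z+5)\,k_2&=2\beta^{1+z}(z+1)(z+2)+\gamma p_-(z)-\gamma q^{3+z}p_+(z).
\end{align*}
Here $q^{3+z}:=0$ if $q=0$. Define real numbers $a_j,b_j$ by
\[
2\beta^{1+z}=a_1-zb_1,\qquad \gamma q^{3+z}=a_2-zb_2 .
\]
Thus $b_1=2\beta\sin(\tau\log\frac1\beta)/\tau$ and $b_2=\gamma q^3\sin(\tau\log\frac1q)/\tau$. We claim that
\begin{equation}\label{eq:ab}
|a_1|\le2,\qquad b_1\ge-\tfrac3{16},\qquad|b_2|\le\tfrac14,\qquad\delta|a_2|\le\tfrac19,\qquad\delta|b_2|\le\tfrac1{12}.
\end{equation}
The first bound is clear. The second follows from $\frac{\sin y}y\ge-\frac14$ and $2\beta\log\frac1\beta\le\frac2e<\frac34$. For the other three, note that $\gamma\delta=2/(1+q)^2$. The functions $\gamma q^3\log\frac1q$, $\gamma\delta q^3$ and $\gamma\delta q^3\log\frac1q$ increase on $[0,\frac12]$. Their values at $q=\frac12$ are $\frac13\log2$, $\frac19$ and $\frac19\log2$.

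\medskip
\textbf{Step 2}: We have
\begin{align*}
A_0(-z)&=-z\,(1+X)(4+X)\cdot(z+3),\\
A_1(-z)&=-z\,(1+X)(3-z)\cdot(z+2)(z+4),\\
A_2(-z)&=-z\,(2-z)(4-z)\cdot(z+1)(z+3)(z+5).
\end{align*}

\emph{Degree $0$.} Taking real parts and using \eqref{eq:ab},
\[
S_0=X(1+X)(4+X)(1+b_1-b_2)\ge\tfrac9{16}X(1+X)(4+X).
\]

\emph{Degree $1$.} The function $N(z):=(z+2)(z+4)(1-k_1(z))$ vanishes at $0$. Subtracting $N(0)$ term by term, we get
\[
\frac{N(z)}z=z+6-\gamma-2\beta\Big(\beta^z+2\,\frac{\beta^z-1}z\Big)+\gamma q^3\Big(q^z+(3+\delta)\frac{q^z-1}z\Big).
\]
Since $S_1=X(1+X)\Re[(3-z)N(z)/z]$, it follows that
\[
\frac{S_1}{X(1+X)}=X+18-3\gamma(1-q^3)-4\beta-a_1+\delta(\gamma q^3-a_2)+(X+6)b_1-(X+9+3\delta)b_2 .
\]
Now $3\gamma(1-q^3)=9\,\E R_2\le7$ and $a_2\le\gamma q^3$. By \eqref{eq:ab}, the right side is at least
\[
\tfrac9{16}X+18-7-4-2-\tfrac98-\tfrac94-\tfrac14=\tfrac9{16}X+\tfrac{11}8 .
\]

\emph{Degree $2$.} For real $b,d$ we have
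\[
(2-z)(4-z)(z^2+bz+d)=X^2+(6b-d-8)X+8d+z\big((6-b)X+8b-6d\big).
\]
We apply this to $(z+1)(z+2)$ and to $p_\pm$. Moreover, the imaginary part of $(2-z)(4-z)(z+1)(z+3)(z+5)$ is $\tau(X^2+23X+94)$. Therefore
\begin{align*}
\frac{S_2}X={}&X^2+23X+94-3a_1(X+4)+b_1(X+4)^2-3\gamma\delta(X+10-6\delta)\\
&-3\delta a_2(X+10+6\delta)-b_2\big(X^2+(20+9\delta-3\delta^2)X+64+72\delta+24\delta^2\big).
\end{align*}
Here $\gamma\delta=(1+\delta)^2/2\le2$. The quantity $3\gamma\delta(10-6\delta)=3(1+\delta)^2(5-3\delta)$ is largest at $\delta=\frac79$, where it is less than $26$. With \eqref{eq:ab} we obtain
\begin{align*}
\frac{S_2}X&\ge X^2+23X+94-6(X+4)-\tfrac3{16}(X+4)^2-(6X+26)\\
&\qquad-\tfrac13(X+16)-\big(\tfrac14X^2+\tfrac{23}4X+24\big)\\
&\ge\tfrac9{16}X^2+3X+11 .
\end{align*}

\medskip
\textbf{Step 3}: Let $l\ge3$. Then
\[
A_l(-i\tau)=\prod_{j\in\{l-2,\,l,\,l+2\}}\big(j(j+1)+\tau^2-i\tau\big).
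\]
Since $j(j+1)+\tau^2\ge2|\tau|\sqrt{j(j+1)}$, the argument of each factor is at most $\arcsin\frac1{2j+1}$ in absolute value. These three bounds add up to less than $0.58$ for $l=3$ and to less than $0.4$ for $l\ge4$. Hence
\begin{equation}\label{eq:arg}
S_3\ge|A_3(i\tau)|\,\big(0.83-|k_3|\big),\qquad S_l\ge|A_l(i\tau)|\,\big(0.92-|k_l|\big)\quad(l\ge4).
\end{equation}

Next we bound $k_l$. By \eqref{eq:H}, with $y=1+X$,
\[
|H_3|^2=\frac y{(y+15)(y+35)}\le\frac1{(\sqrt{15}+\sqrt{35})^2},\qquad |H_4|\le\frac{|z|}{|(z+5)(z+7)|}\le\frac1{12},
\]
and $|H_{l+2}|\le|H_l|$. So $|H_l|\le0.105$ for all $l\ge3$, and
\[
|k_l|\le0.21(1-q)+\E\big[R_2|P_l(Z_2)|\big].
\]
We evaluate this with \eqref{eq:means}, noting that $\E R_2$ is convex in $q$.
\begin{itemize}
\item Let $l\ge4$. Then $|k_l|\le0.21(1-q)+\E R_2\le0.89$, as one checks at $q=0$ and $q=\frac12$.
\item Let $l=3$ and $q\le\frac14$. On $[0,1]$ we have $-\frac12\le P_3(y)\le y$, so $|P_3(y)|\le\frac{1+y}2$. Then $|k_3|\le0.21(1-q)+\frac12\E R_2+\frac{1+q}4\le0.82$, as one checks at $q=0$ and $q=\frac14$.
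\item Let $l=3$ and $q\ge\frac14$. Then $Z_2\ge2\sqrt q/(1+q)\ge\frac45$. On $[\frac45,1]$ the polynomial $P_3$ is positive and convex, and so $P_3(y)\le4y-3$. Since $\E[R_2(4Z_2-3)]=\frac{2q}{1+q}\le\frac23$, we get $|k_3|\le0.1575+\frac23<0.825$.
\end{itemize}
By \eqref{eq:arg}, in all cases $S_l\ge0.005\,|A_l(i\tau)|\ge0.005\,((l-2)^2+\tau^2)^3$. This proves the lemma.
\end{proof}

\begin{rem}
For elastic collisions the formulae of Step 2 reduce to
\[
S_0=\tau^2(1+\tau^2)(4+\tau^2),\quad S_1=\tau^2(1+\tau^2)(6+\tau^2),\quad S_2=\tau^2(\tau^4+11\tau^2+46).
\]
\end{rem}

\subsection{Proof of Theorem \ref{thm:ineq}}

Let $\cV$ be the six-dimensional space spanned by the functions $|x|^{-1}Y(x/|x|)$ with $l\in\{0,2\}$.

\begin{lem}\label{lem:one}
There is $\chi\in\cV$ such that $\int_{|x|>1}|\nabla(\psi-\chi)|^2\,\dd x\le CD_0(h)$. In particular $D_0(h)\ge0$.
\end{lem}

\begin{proof}
By \eqref{eq:psiY} and Lemma \ref{lem:symbol}, we have $\int(\psi_Y')^2\dd t\le CJ_l(u_Y)$ for every $l$. We also have $l(l+1)\int\psi_Y^2\,\dd t\le CJ_l(u_Y)$ for $l\ge3$. The latter bound holds for $l=1$ too, since then $\psi_Y=(\partial+3)u_Y'$. Summing with \eqref{eq:sum} and Lemma \ref{lem:plancherel},
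\begin{equation}\label{eq:coercive}
\sum_Y\int_\R(\psi_Y')^2\,\dd t+\sum_{Y:\ l\ne0,2}l(l+1)\int_\R\psi_Y^2\,\dd t\le CD_0(h).
\end{equation}
Let $\chi\in\cV$ have the coefficients $\psi_Y(0)$. Put $\eta_Y:=\psi_Y-\psi_Y(0)$ for $l\in\{0,2\}$, and $\eta_Y:=\psi_Y$ otherwise. Then
\[
\int_{|x|>1}|\nabla(\psi-\chi)|^2\,\dd x=\sum_Y\int_0^\infty\Big((\eta_Y'-\eta_Y)^2+l(l+1)\eta_Y^2\Big)e^{-t}\,\dd t .
\]
For $l\in\{0,2\}$ and $t\ge0$, the Cauchy--Schwarz inequality gives $\eta_Y(t)^2\le t\int_\R(\psi_Y')^2$. The claim now follows from \eqref{eq:coercive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
The bracket $[\,\cdot\,]$ annihilates affine functions, so we may replace $\varphi_h$ by $|\cdot|^3*h$ in the definition of $D_w(h)$. Hence both sides of \eqref{eq:two} are unchanged if $h,w,\tilde w$ undergo the same Euclidean motion. Under a dilation by $b>0$, both sides are multiplied by $b^4$.

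The case $w=\tilde w$ is thus contained in Lemma \ref{lem:one}. Otherwise we may assume $w=0$ and $\tilde w=(0,0,2)$. Put
\[
D:=D_0(h)+D_{\tilde w}(h),\qquad\Omega:=\{|x|>1\},\qquad\tilde\Omega:=\{|x-\tilde w|>1\}.
\]
Let $\tilde\cV$ be the translate of $\cV$ centered at $\tilde w$. Lemma \ref{lem:one}, applied at both centres, gives $\chi\in\cV$ and $\tilde\chi\in\tilde\cV$ with
\begin{equation}\label{eq:both}
\int_\Omega|\nabla(\psi-\chi)|^2+\int_{\tilde\Omega}|\nabla(\psi-\tilde\chi)|^2\le CD .
\end{equation}
By the triangle inequality,
\[
\int_{\Omega\cap\tilde\Omega}|\nabla\chi-\nabla\tilde\chi|^2\le CD .
\]
The left side is a positive definite quadratic form on $\cV\times\tilde\cV$. Indeed, if it vanishes, then $\nabla\chi=\nabla\tilde\chi$ on $\R^3\setminus\{0,\tilde w\}$ by real analyticity. So $\nabla\chi$ is bounded near $0$. Since $\chi$ is homogeneous of degree $-1$, this forces $\chi=0$, and in the same way $\tilde\chi=0$.

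All norms on the finite-dimensional space $\cV\times\tilde\cV$ are equivalent, so $\int_\Omega|\nabla\chi|^2+\int_{\tilde\Omega}|\nabla\tilde\chi|^2\le CD$. The sets $\Omega$ and $\tilde\Omega$ cover $\R^3$ except for one point. Hence \eqref{eq:both} and Lemma \ref{lem:norm} give
\[
96\pi\norm h^2=\int_{\R^3}|\nabla\psi|^2\le CD,
\]
which is \eqref{eq:two}.

Finally, integrating \eqref{eq:two} against $f\otimes f$ gives $\int D_w(h)f(\dd w)\ge2\kappa\,\nu(f)\norm h^2$, and likewise for $g$. With \eqref{eq:polar}, this proves \eqref{eq:diss}.
\end{proof}

\section{Proofs for the time-dependent case}\label{sec:time}

\subsection{The contraction estimate}

\begin{proof}[Proof of Theorem \ref{thm:tanaka}]
Let $h_t:=f_t-g_t\in\cM$ and $\dot h_t:=Q(f_t,f_t)-Q(g_t,g_t)$. Locally uniformly in $t$, we have $\int(1+|v|)\,\dd|\dot h_t|\le C$ and $|\varphi_{h_t}(x)|\le C|x|$. For fixed $x$, the map $t\mapsto\varphi_{h_t}(x)$ is continuous, because $G(x,\cdot)$ grows at most linearly.

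By Lemma \ref{lem:norm}, the symmetry of $G$ and \eqref{eq:weak}, we have for $a<b$
\[
\norm{h_b}^2-\norm{h_a}^2=\int(\varphi_{h_a}+\varphi_{h_b})\,\dd(h_b-h_a)=\int_a^b\!\!\int(\varphi_{h_a}+\varphi_{h_b})\,\dd\dot h_r\,\dd r .
\]
We sum this over a partition of $[s,t]$ and let the mesh tend to zero. Dominated convergence gives
\[
\norm{h_t}^2-\norm{h_s}^2=2\int_s^t\!\!\int\varphi_{h_r}\,\dd\dot h_r\,\dd r .
\]
So $\norm{h_t}^2$ is locally absolutely continuous. By \eqref{eq:diss}, its derivative is at most $-2\kappa(\nu(f_t)+\nu(g_t))\norm{h_t}^2$ for almost every $t$. This gives \eqref{eq:tanaka}.
\end{proof}

\subsection{A lower bound for moments}

A collision of a fast particle with a slow one increases, on average, the moments of order $p<\alpha$. The next lemma makes this quantitative. For $n\in[1,\infty]$, let $Q_n$ be defined by \eqref{eq:Q} with the rate $|v-w|$ replaced by $|v-w|\wedge n$.

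\begin{lem}\label{lem:povzner}
Let $1<p<\alpha$, let $n,L\in[1,\infty]$, and put $\varphi(v):=(|v|\wedge L)^p$. If $f$ is a probability measure with $M_1(f)\le2$ and $\int(|v|\wedge n)\varphi\,\dd f<\infty$, then
\[
\int\varphi\,\dd Q_n(f,f)\ge c\int(|v|\wedge n)\,\varphi\,\dd f-4\int\varphi\,\dd f-C,
\]
where $c,C>0$ depend only on $p$ and $\varrho$.
\end{lem}

\begin{proof}
Let $v\ne0$ and $|w|\le|v|$. For all $y$ we have $\varphi(y)\ge\varphi(v)\,(1\wedge|y|/|v|)^p$. Therefore
\[
[\varphi](v,w)\ge\big(\Theta(v,w)-1\big)\varphi(v)-\varphi(w),\qquad
\Theta(v,w):=\E\Big[\Big(1\wedge\frac{|v'|}{|v|}\Big)^p+\Big(1\wedge\frac{|w'|}{|v|}\Big)^p\Big].
\]
The function $\Theta$ is continuous and homogeneous of degree $0$, and $\Theta(v,0)=m(p)>1$. So there are $c_0>0$ and $\eta\in(0,\frac12)$ with $\Theta\ge1+2c_0$ for $|w|\le\eta|v|$. It follows that
\[
(|v-w|\wedge n)\,[\varphi](v,w)\ge(|v|\wedge n)\,\varphi(v)\,\big(c_0\1_{\{|w|\le\eta|v|\}}-2\,\1_{\{|w|>\eta|v|\}}\big)-2|v|\varphi(w).
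\]
We integrate, use the symmetry in $(v,w)$, and extend the negative terms to all pairs. This gives
\[
\int\varphi\,\dd Q_n(f,f)\ge\int(|v|\wedge n)\,\varphi(v)\Big(c_0-(c_0+2)f\big(\{w:|w|>\eta|v|\}\big)\Big)f(\dd v)-4\int\varphi\,\dd f .
\]
By Markov's inequality, the large bracket is at least $c_0/2$ outside a ball whose radius depends only on $c_0$ and $\eta$. Inside this ball the integrand is bounded by a constant.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flow}}

Uniqueness of the isoenergetic solution follows from Theorem \ref{thm:tanaka}. So does uniqueness of $F_\varrho$, since $\nu>0$ on $\cP$. For $\varrho=1$, every probability measure with finite second moment is the initial value of a solution that conserves momentum and energy (\cite{LM1}, see also \cite[Section 1.3]{LM2}), and the standard Maxwellian is stationary. Steps 1--3 prove the two existence statements for $\varrho<1$. Step 4 proves \eqref{eq:exp} for all $\varrho$.

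\medskip
\textbf{Step 1}: Let $\varrho<1$, $f_0\in\cP$ and $n\ge6$. Let $U_n$ be the uniform distribution on the sphere $\{|v|=n\}$. Consider the equation $\partial_tf=B_n(f)$, where
\begin{align*}
B_n(f)&:=Q_n(f,f)+\epsilon_n(f)\,(U_n-f),\\
\epsilon_n(f)&:=\frac{\beta q}{2(n^2-3)}\iint(|v-w|\wedge n)\,|v-w|^2f(\dd v)f(\dd w).
\end{align*}
For $f\in\cP$ we have $0\le\epsilon_n(f)\le1/n$, and $B_n(f)\in\cM_0$ by \eqref{eq:loss}. Also $B_n(f)\ge-(n+1)f$. So $T_n(f):=f+B_n(f)/(n+1)$ maps $\cP$ into itself.

For the norm $\int(1+|v|^2)\,\dd|h|$, the set $\cP$ is closed and convex, and $T_n$ is Lipschitz on it. Picard iteration of
\[
f_t=e^{-(n+1)t}f_0+(n+1)\int_0^te^{-(n+1)(t-s)}\,T_n(f_s)\,\dd s
\]
therefore yields a global solution $f^n_t\in\cP$.

The maps $t\mapsto f_t^n$ are Lipschitz in total variation, uniformly in $n$, and take values in $\cK$. By the Arzel\`a--Ascoli theorem, a subsequence converges weakly for every $t$ to a continuous curve $(f_t)$ in $\cK$. Since $\epsilon_n\le1/n$ and the second moments are bounded, $(f_t)$ satisfies \eqref{eq:weak}.

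\medskip
\textbf{Step 2}: We show that no energy is lost in this limit. Fix $p\in(1,\alpha)$. On $\cP$ we have $M_1\le2$ and $M_p\le3$. Lemma \ref{lem:povzner} with $L=\infty$ gives
\[
\frac{\dd}{\dd t}M_p(f_t^n)\ge c\int(|v|\wedge n)|v|^p\,\dd f_t^n+n^p\epsilon_n(f_t^n)-C .
\]
Hence, for all $t\ge0$,
\begin{equation}\label{eq:apriori}
\int_t^{t+1}\Big(\int(|v|\wedge n)|v|^p\,\dd f_s^n+n^p\epsilon_n(f_s^n)\Big)\dd s\le C .
\end{equation}
Every $f\in\cP$ gives mass at least $\frac23$ to $\{|w|\le3\}$. For such $w$ and $|v|>n$ we have $|v-w|\ge|v|/2$. Therefore $\epsilon_n(f)\ge c\,n^{-1}\int_{|v|>n}|v|^2\dd f$. Treating $|v|\le n$ and $|v|>n$ separately, we deduce from \eqref{eq:apriori} that
\[
\int_t^{t+1}\!\!\int_{|v|>L}|v|^2\,\dd f_s^n\,\dd s\le C\big(L^{1-p}+n^{1-p}\big),\qquad L\ge1 .
\]
Letting $n\to\infty$ gives $\int_t^{t+1}\int(|v|\wedge L)^2\,\dd f_s\,\dd s\ge3-CL^{1-p}$. Since $M_2(f_s)\le3$, we conclude that $M_2(f_s)=3$ for almost every $s$. So $(f_t)$ is isoenergetic. By Fatou's lemma, \eqref{eq:apriori} also yields
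\begin{equation}\label{eq:Mp}
\int_t^{t+1}M_{p+1}(f_s)\,\dd s\le C,\qquad t\ge0 .
\end{equation}

\medskip
\textbf{Step 3}: We construct $F_\varrho$. On $\cP$, Jensen's inequality gives $\nu\ge M_1$, and H\"older's inequality gives $3\le M_1^{1-1/p}M_{p+1}^{1/p}$. With \eqref{eq:Mp}, this implies $\int_t^{t+1}\nu(f_s)\,\dd s\ge c$ for all $t$.

Apply Theorem \ref{thm:tanaka} to $(f_t)$ and its time shifts. This gives $\sup_{s\ge0}\norm{f_{t+s}-f_t}\to0$ as $t\to\infty$. So $f_t$ converges to some $F_\varrho\in\cK$. By \eqref{eq:Mp}, there are times $t_j\to\infty$ with $f_{t_j}\in\cP$ and $M_{p+1}(f_{t_j})$ bounded. Since $p+1>2$, it follows that $F_\varrho\in\cP$. Writing \eqref{eq:weak} on $[t,t+1]$ and letting $t\to\infty$ shows that $Q(F_\varrho,F_\varrho)=0$.

\medskip
\textbf{Step 4}: Let $\varrho\in[0,1]$, and let $(f_t)$ be any isoenergetic solution. Theorem \ref{thm:tanaka} with $g_t=F_\varrho$ gives
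\[
\norm{f_t-F_\varrho}\le e^{-\kappa\nu(F_\varrho)t}\operatorname{diam}\cK .
\]
Since $\nu$ is continuous on $\cK$, there is $t_0$, depending only on $\varrho$, such that $\nu(f_t)\ge\frac12\nu(F_\varrho)$ for $t\ge t_0$. Inserting this bound for both solutions into \eqref{eq:tanaka} proves \eqref{eq:exp} with $\lambda=\kappa\,\nu(F_\varrho)$. \qed

\section{Proofs for the stationary case}\label{sec:stat}

We first show that a tail bound need not be assumed, because it follows from the equation.

\begin{lem}\label{lem:moments}
Every stationary solution $f$ satisfies $M_s(f)<\infty$ for $0\le s<1+\alpha$. In particular $M_2(f)<\infty$.
\end{lem}

\begin{proof}
Dilations preserve \eqref{eq:S}, so we may assume $M_1(f)\le2$. Let $1<p<\alpha$, and apply Lemma \ref{lem:povzner} with $n=\infty$ and $L<\infty$. Then $\varphi$ is bounded, so $\int\varphi\,\dd Q(f,f)=0$ and
\[
c\int|v|\,\varphi\,\dd f\le C+4\int\varphi\,\dd f\le C+4\,(8/c)^p+\frac c2\int|v|\,\varphi\,\dd f .
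\]
All integrals are finite. We absorb the last term and let $L\to\infty$, which gives $M_{p+1}(f)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stat}]
Steps 1, 2 and 3 prove (i), (ii) and (iii). We write $F=F_\varrho$.

\medskip
\textbf{Step 1}: The maps $v\mapsto a+bv$ preserve \eqref{eq:S}, so the laws listed in (i) are stationary. Conversely, let $f$ be stationary and not a point mass. By Lemma \ref{lem:moments}, a translation and a dilation turn $f$ into a stationary solution in $\cP$. By Theorem \ref{thm:flow}, this solution is $F$.

\medskip
\textbf{Step 2}: Orthogonal maps preserve $\cP$ and \eqref{eq:S}. By uniqueness they preserve $F$.

It remains to show that $|V|$ has a density. Stationarity gives, for every Borel set $B\subset[0,\infty)$,
\[
\iint|v-w|\,\1_B(|v|)\,F(\dd v)F(\dd w)=\iint|v-w|\,\mathbb P(|v'|\in B)\,F(\dd v)F(\dd w).
\]
For $v\ne w$, the vector $v'$ is uniform on a sphere of positive radius with centre $(1-\frac\beta2)v+\frac\beta2w$. By isotropy $F$ has no atoms outside the origin, so this centre is nonzero for almost all such pairs. In that case $|v'|^2$ is uniform on an interval. Hence the right side vanishes when $B$ is a Lebesgue null set. Since $\int|v-w|F(\dd w)>0$ for all $v$, we get $\mathbb P(|V|\in B)=0$.

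\medskip
\textbf{Step 3}: Let $\varrho<1$. For complex $s$ with $\Re s>1$, put
\[
E_s(v,w):=|v-w|\,\big[\,|\cdot|^s\big](v,w)-(m(s)-1)\big(|v|^{s+1}+|w|^{s+1}\big).
\]
This function is symmetric and vanishes at $w=0$. For fixed $\sigma$, the velocities $v',w'$ are Lipschitz in $w$. The mean value theorem therefore gives
\[
|E_s(v,w)|\le C\,|v|^{\Re s}\,|w|\qquad\text{for }|w|\le|v|,
\]
locally uniformly in $s$. By Lemma \ref{lem:moments}, the function $E(s):=\frac12\iint E_s\,\dd F\,\dd F$ is holomorphic for $1<\Re s<1+\alpha$.

For $1<\Re s<\alpha$, Lemma \ref{lem:moments} and dominated convergence allow us to test \eqref{eq:S} with $|v|^s$. We obtain
\begin{equation}\label{eq:mellin}
(1-m(s))\,\Lambda(s)=E(s),\qquad\Lambda(s):=\E|V|^{s+1}.
\end{equation}
Let $s_0\ge\alpha$ be the upper abscissa of convergence of $\Lambda$. If $M_3(F)$ were finite, we could test \eqref{eq:S} with $|v|^2$, and \eqref{eq:loss} would force $F$ to be a point mass. So $s_0\le2<1+\alpha$, and \eqref{eq:mellin} extends to $1<\Re s<s_0$ by analytic continuation.

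By Landau's theorem, the Laplace transform of a positive measure is singular at its abscissa of convergence. The only possible singularity of $E/(1-m)$ on the interval $(1,1+\alpha)$ is a simple pole at $\alpha$. Hence $s_0=\alpha$, and this pole is present. Moreover $|m(\alpha+i\tau)|<1$ for real $\tau\ne0$, because $R_1$ and $R_2$ have densities. Consequently there is $a>0$ such that $\Lambda(s)-a/(\alpha-s)$ extends continuously to the line $\Re s=\alpha$.

We now use the Wiener--Ikehara theorem \cite[Chapter III]{Ko} in the following form. Let $N$ be nondecreasing, and let $\int_0^\infty e^{-\zeta t}\dd N(t)$ converge for $\Re\zeta>\zeta_0>0$. If this transform minus $a/(\zeta-\zeta_0)$ extends continuously to $\Re\zeta\ge\zeta_0$, then $N(t)\sim a\,e^{\zeta_0t}/\zeta_0$.

Take $N(t)=\E\big[|V|^3;\,1<|V|\le e^t\big]$. Its transform differs from $\Lambda(2-\zeta)$ by a function holomorphic for $\Re\zeta<3$. So the theorem applies with $\zeta_0=2-\alpha>0$. An integration by parts gives
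\[
\mathbb P(|V|>r)=\int_{\log r}^\infty e^{-3t}\,\dd N(t)\sim\frac a{1+\alpha}\,r^{-1-\alpha},\qquad r\to\infty.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:heat}]
Let $f,g$ be two solutions with the same mean and second moment, and let $h=f-g$. The Hessian of $|\cdot|^3$ is Lipschitz and $h$ has zero mass. Hence $\varphi_h$ is a $C^2$ function with bounded Hessian, and $\Delta\varphi_h=12\,|\cdot|*h$. By truncation and mollification, $\varphi_h$ is an admissible test function. Subtracting the two equations gives
\[
0=\int\varphi_h\,\dd\big(Q(f,f)-Q(g,g)\big)+12\,\theta\iint|x-y|\,h(\dd x)h(\dd y).
\]
The last integral is a negative multiple of $\int|\widehat h|^2|\xi|^{-4}\dd\xi$, so it is nonpositive. By \eqref{eq:diss}, $(\nu(f)+\nu(g))\norm h^2=0$. If $\nu(f)+\nu(g)=0$, then $f$ and $g$ are the same point mass. So $f=g$ in either case. Isotropy follows by taking for $g$ the image of $f$ under an orthogonal map about its mean.
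\end{proof}

\end{document}
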